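\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{df}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\def\p{\partial}
\def\R{\mathbb{R}}
\def\Sph{\mathbb{S}}
\def\Ric{\mathrm{Ric}}
\def\II{\mathrm{II}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\title[Total horizon area of static metrics]{Total horizon area of static metrics with positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M^n,g,V)$, $n\ge3$, be a compact static vacuum manifold with scalar curvature $n(n-1)$ and any number of horizons. We prove that the total area of the horizons is at most the area of the unit sphere $\Sph^{n-1}$, with equality only for the hemisphere. This is the static vacuum case of the conjecture that de Sitter space has the largest entropy. When $n=3$, we also prove that a cosmological horizon of area $A$ and the remaining horizons, of total area $B$, satisfy the sharp inequality $A+2B\le4\pi$.
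\end{abstract}

\maketitle

\section{Introduction}

In \cite{MT1}, Miao and Tam characterized the critical points of the volume functional, among metrics with constant scalar curvature and a given boundary metric, by the equation $-(\Delta\lambda)g+\nabla^2\lambda-\lambda\Ric=g$. In \cite{MT2}, they classified its Einstein and conformally flat solutions. The present paper concerns the homogeneous equation
\begin{equation}\label{static}
-(\Delta V)g+\nabla^2V-V\Ric=0 .
\end{equation}
It says that $-V^2dt^2+g$ solves the vacuum Einstein equations with cosmological constant $\Lambda=R/2$, where $R$ is the scalar curvature of $g$.

\begin{df}
A {\bf static triple} $(M^n,g,V)$ is a compact manifold with nonempty smooth boundary, a metric with $R=n(n-1)$, and a solution $V$ of \eqref{static} which is positive in the interior and zero on $\p M$. The components $\Sigma_1,\dots,\Sigma_k$ of $\p M$ are the {\bf horizons}. The constant $\kappa_i=|\nabla V|$ on $\Sigma_i$ is the {\bf surface gravity} of $\Sigma_i$.
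\end{df}

The basic example is the hemisphere $\Sph^n_+$, which represents de Sitter space. Its boundary has area $\omega=|\Sph^{n-1}|$. Following Gibbons and Hawking \cite{GH}, one regards $\frac14|\p M|$ as the entropy of a static triple. It is conjectured that, for given $\Lambda>0$, de Sitter space has the largest entropy. This is the $N$-bound of Bousso \cite{Bousso}, who argued for it in spherical symmetry; see also \cite{Banks}. In higher dimensions it can fail in the presence of fluxes \cite{BDM}. For static triples, the question is whether $|\p M|\le\omega$. The following results are known:
\begin{enumerate}
\item[(i)] {\em If $n=3$ and $\p M$ is connected, then $|\p M|\le4\pi$ {\rm(}Boucher, Gibbons and Horowitz \cite{BGH}, Shen \cite{Shen}{\rm)}. For several horizons the same argument gives $\sum\kappa_i|\Sigma_i|\le2\pi\sum\kappa_i\chi(\Sigma_i)$.}
\item[(ii)] {\em If all the $\kappa_i$ are equal, then $V^2dt^2+g$ is a smooth Einstein metric on a closed manifold, and Bishop's theorem gives $|\p M|\le\omega$ {\rm(}Gibbons, Hartnoll and Pope \cite{GHP}{\rm)}.}
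\item[(iii)] {\em If $n=3$, each stable horizon has area at most $4\pi/3$ {\rm(}\cite{SNKM,HSN}{\rm)}, and at most one horizon is unstable {\rm(}Ambrozio \cite{Ambrozio}{\rm)}.}
\end{enumerate}
Borghini and Mazzieri \cite{BM} refined (i) by comparison with the Schwarzschild--de Sitter metrics. For a single black hole in four spacetime dimensions, Maeda, Koike, Narita and Ishibashi \cite{MKNI} derived the bound on the total area from the monotonicity of a quasi-local mass, under further hypotheses.

The bounds on $|\p M|$ that follow from (i) and (iii) grow with the number of horizons, while (ii) excludes even Schwarzschild--de Sitter space. On the other hand, static triples with many horizons are now known to exist. They were found numerically in \cite{DGSW} and constructed in \cite{LR,Ozuch,Many}. In \cite{Many} there are arbitrarily many black holes, with arbitrary mass ratios.

Our first result answers the question in every dimension, with no assumption on the horizons.

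\begin{thm}\label{main1}
Let $(M^n,g,V)$ be a static triple. Then
\begin{equation}\label{weighted}
\sum_{j=1}^k\kappa_j|\Sigma_j|\le\omega\,\min_i\kappa_i .
\end{equation}
In particular, $|\p M|\le\omega$. Equality holds in either inequality if and only if $(M,g)$ is isometric to $\Sph^n_+$.
\end{thm}

Next we ask how this area can be shared among the horizons. For a horizon $\Sigma$ with unit normal $\nu$, let $\mu(\Sigma)$ be the first eigenvalue of the stability operator $-\Delta_\Sigma-\Ric(\nu,\nu)$. We call $\Sigma$ {\em cosmological} if $\mu(\Sigma)\le0$. When $n=3$, every horizon of area at least $4\pi/3$ is cosmological; see \eqref{GB}.

\begin{thm}\label{main2}
Let $(M^n,g,V)$ be a static triple with a cosmological horizon $\Sigma$. Put $A=|\Sigma|$ and $B=|\p M\setminus\Sigma|$.
\begin{enumerate}
\item[(i)] We have $B\le A$, $B<\omega/2$ and
\begin{equation}\label{mu}
-\mu(\Sigma)\le(n-1)\Big(1-\frac B\omega\Big)\Big(1-\Big(\frac BA\Big)^{\frac n{n-1}}\Big).
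\end{equation}
\item[(ii)] If $n=3$, then
$$A+2B\le4\pi .$$
Equality holds if and only if $(M,g)$ is the hemisphere or the Nariai cylinder $[0,\pi/\sqrt3]\times\Sph^2(1/\sqrt3)$.
\end{enumerate}
\end{thm}

It follows that, for $n=3$, we have $B\le4\pi/3=4\pi/\Lambda$, with equality only for the cylinder. Thus, in the presence of a cosmological horizon, the classical bound for one black hole holds for all the black holes together. We do not treat spacetimes which are not static. We also do not prove the stronger inequality $A+\sqrt{AB}+B\le4\pi$, which is an equality on the Schwarzschild--de Sitter family.

The proofs have parallels with the two methods of \cite{MT2}. In the Einstein case, Miao and Tam restrict their equation to the geodesics issuing from a critical point of the potential, and conclude with Bishop's theorem. Without the Einstein condition, the restricted equation no longer determines the potential. It does, however, cancel the unknown Ricci term in the Riccati equation, as in the weighted comparison theory of Qian \cite{Qian}. Our main observation is that the geodesics should issue from a point {\em on a horizon}. The resulting bound then involves the surface gravity of that horizon only.

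In the conformally flat case, Miao and Tam follow a foliation inward from one boundary component and obtain a warped product. We follow a foliation by light fronts, and obtain an inequality which is an equality on the static warped products. The monotonicity used in this step goes back to Galloway \cite{Galloway} and Brendle \cite{Brendle}; see also \cite{WY,BF}. Related inequalities were applied to horizons with $\Lambda<0$ by Harvie and Wang \cite{HW}.

The paper is arranged as follows. Section 2 contains the proof of Theorem \ref{main1}. In Section 3, we recall the warped-product triples and use them to test the constants. Theorem \ref{main2} is proved in Section 4. An appendix supplies the defining function used there. Throughout, $M$ is connected and $n\ge3$, and all data are smooth up to the boundary.

\section{Geodesics issuing from a horizon}

Let $(M^n,g,V)$ be a static triple, and let $M^\circ$ be the interior of $M$. Taking the trace of \eqref{static}, we get
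\begin{equation}\label{hess}
\Delta V=-nV,\qquad \nabla^2V=V(\Ric-ng).
\end{equation}
Along a geodesic, $V$ therefore solves a homogeneous linear equation of second order. Since $V>0$ in $M^\circ$, it follows that $\nabla V\ne0$ on $\p M$. Since $\nabla^2V=0$ on $\p M$, the boundary is totally geodesic and $|\nabla V|$ is constant on each horizon. The divergence theorem gives
\begin{equation}\label{flux}
n\int_MV\,dv=\sum_{j=1}^k\kappa_j|\Sigma_j| .
\end{equation}

Fix $p\in\Sigma_i$. Let $S^+$ be the open hemisphere of unit vectors $\xi\in T_pM$ for which
$$b(\xi):=\la\nabla V(p),\xi\ra>0 .$$
For $\xi\in S^+$, let $\gamma_\xi(s)=\exp_p(s\xi)$. Let $\ell(\xi)\in(0,\infty]$ be the first positive time at which $\gamma_\xi$ meets $\p M$ or is conjugate to $p$. Since $\gamma_\xi$ leaves $\p M$ transversally, the set
$$U=\{(s,\xi)\ |\ \xi\in S^+,\ 0<s<\ell(\xi)\}$$
is open. On $U$, write the pull-back of $dv$ as $J(s,\xi)\,ds\,d\xi$.

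\begin{lma}\label{cover}
Every $q\in M^\circ$ is of the form $\gamma_\xi(s)$ with $\xi\in S^+$ and $0<s\le\ell(\xi)$.
\end{lma}

\begin{proof}
As $\p M$ is totally geodesic, the metric on the double of $M$ is of class $C^2$. Take a shortest path from $p$ to $q$ in the double, and fold it into $M$ by the reflection. The length does not change, so the folded path $\gamma$ is a minimizing geodesic contained in $M$.

A geodesic which is tangent to $\p M$ stays in $\p M$. Since $q\in M^\circ$, the path $\gamma$ is transverse to $\p M$ at $p$ and does not touch $\p M$ again. Being minimizing, it has no conjugate point before $q$.
\end{proof}

\begin{lma}\label{riccati}
Let $\xi\in S^+$. Then the following hold:
\begin{enumerate}
\item[(i)] $\ell(\xi)\le\pi$, and for $0<s<\ell(\xi)$,
\begin{equation}\label{density}
V(\gamma_\xi(s))\,J(s,\xi)\le b(\xi)\sin^ns .
\end{equation}
\item[(ii)] If equality holds in \eqref{density} for all such $s$, then $\ell(\xi)=\pi$ and $V(\gamma_\xi(s))=b(\xi)\sin s$. Moreover, the geodesic spheres about $p$ have shape operator $(\cot s)I$ along $\gamma_\xi$.
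\end{enumerate}
\end{lma}

\begin{proof}
Write $V$ for $V\circ\gamma_\xi$, and let $S$ be the shape operator of the geodesic spheres. The Riccati equation and \eqref{hess} give
$$
(\operatorname{tr}S)'=-|S|^2-\Ric(\gamma_\xi',\gamma_\xi'),\qquad
\Big(\frac{V'}V\Big)'=-\Big(\frac{V'}V\Big)^2+\Ric(\gamma_\xi',\gamma_\xi')-n .
$$
Put $u=(\log VJ)'=\operatorname{tr}S+V'/V$. When we add the two equations, the Ricci terms cancel. The Cauchy--Schwarz inequality, applied to $V'/V$ and the $n-1$ eigenvalues of $S$, then gives
\begin{equation}\label{CS}
u'=-|S|^2-\Big(\frac{V'}V\Big)^2-n\le-\frac{u^2}n-n .
\end{equation}
Hence $y=(VJ)^{1/n}$ satisfies $y''+y\le0$.

Near $s=0$, both $V/s$ and $J/s^{n-1}$ are smooth, with values $b(\xi)$ and $1$ at $s=0$. So $y$ is smooth there, with $y(0)=0$ and $y'(0)=b(\xi)^{1/n}$. For $s<\min\{\ell(\xi),\pi\}$, the function $y'\sin s-y\cos s$ is nonincreasing and starts at $0$. Thus $y/\sin s$ is nonincreasing, and $y\le b(\xi)^{1/n}\sin s$. Since $y>0$ on $(0,\ell(\xi))$, we must have $\ell(\xi)\le\pi$. This proves (i).

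In the situation of (ii), we have $u=n\cot s$, and equality holds in \eqref{CS}. Hence $V'/V=\cot s$ and $S=(\cot s)I$. By the definition of $\ell(\xi)$, the product $VJ$ vanishes at $s=\ell(\xi)$. Therefore $\ell(\xi)=\pi$.
\end{proof}

\begin{thm}\label{bishop}
Let $(M^n,g,V)$ be a static triple. For every $i$,
\begin{equation}\label{volume}
n\int_MV\,dv\le\kappa_i\,\omega .
\end{equation}
If equality holds for some $i$, then $(M,g)$ is isometric to $\Sph^n_+$.
\end{thm}

\begin{proof}
The points $\gamma_\xi(\ell(\xi))$ lie on $\p M$ or are critical values of $\exp_p$, so they form a set of measure zero. By Lemmas \ref{cover} and \ref{riccati},
\begin{equation}\label{chain}
\int_MV\,dv\le\int_UVJ\,ds\,d\xi\le\int_{S^+}b(\xi)\,d\xi\int_0^\pi\sin^ns\,ds .
\end{equation}
Let $\mathbb B^m$ be the unit ball in $\R^m$, and recall that $|\Sph^{m+1}|=2\pi|\mathbb B^m|$. Then
$$
\int_{S^+}b(\xi)\,d\xi=\kappa_i|\mathbb B^{n-1}|=\frac{\kappa_i|\Sph^n|}{2\pi},\qquad
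\int_0^\pi\sin^ns\,ds=\frac{|\Sph^{n+1}|}{|\Sph^n|}.
$$
So the right side of \eqref{chain} equals $\kappa_i|\mathbb B^n|=\kappa_i\omega/n$.

Suppose that equality holds. The continuous nonnegative function $b\sin^ns-VJ$ has integral zero over the open set $U$, so it vanishes on $U$. By Lemma \ref{riccati}(ii), we have $U=(0,\pi)\times S^+$, and the pull-back of $g$ is $ds^2+\sin^2s\,g_{S^+}$. With this metric, $U$ is the open unit hemisphere.

Since $V=0$ at $s=\pi$, Lemma \ref{cover} shows that $\exp_p$ is a local isometry from $U$ onto $M^\circ$. The set of points with more than one preimage is open. It has measure zero, because the first inequality in \eqref{chain} is an equality. Hence it is empty, and $M^\circ$ is isometric to the open hemisphere. Passing to the metric completions finishes the proof.
\end{proof}

Choose $i$ so that $\kappa_i$ is smallest. By \eqref{flux} and \eqref{volume},
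$$\kappa_i|\p M|\le\sum_j\kappa_j|\Sigma_j|\le\kappa_i\omega .$$
Equality holds throughout on the hemisphere. Together with the rigidity statement above, this proves Theorem \ref{main1}.

\begin{cor}
A static triple satisfies $|\p M|\le\omega/|\pi_1(M)|$.
\end{cor}

\begin{proof}
Lemmas \ref{cover} and \ref{riccati} use only the completeness of $M$, so they apply to its universal cover. They show that the cover lies within distance $\pi$ of a point. It is therefore compact, as was known for $n=3$ \cite{Ambrozio}. Now apply Theorem \ref{main1} to the cover.
\end{proof}

\begin{rmk}
If $t$ has period $2\pi/\min\kappa_i$, the metric $V^2dt^2+g$ has cone angle $2\pi\kappa_j/\min\kappa_i\ge2\pi$ along $\Sigma_j$. Larger angles than $2\pi$ carry negative curvature, so Bishop's theorem does not apply as it stands. Lemma \ref{cover} shows that they do no harm when the base point lies on a horizon.
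\end{rmk}

\begin{rmk}
Suppose that $\p M=\{V=0\}$ is totally geodesic and that $|\nabla V|$ is a positive constant on each component. Then the proof of \eqref{weighted} needs only the inequalities $V\Ric-\nabla^2V\ge nVg$ and $\Delta V\ge-nV$. These hold if, in addition to $\Lambda=n(n-1)/2$, there is a static perfect fluid whose pressure lies between zero and its density. So the bound $|\p M|\le\omega$ also allows for such matter.
\end{rmk}

\section{Warped-product static metrics}

In this section, we recall the model triples, which are due to Kobayashi \cite{Kobayashi} in the form below. They also appear in \cite[Section 3]{MT2}, where any two potentials of a warped product which depend only on $s$ differ by a multiple of $r'$.

Let $h$ be the unit round metric on $\Sph^{n-1}$, let $a\ge0$, and let $r(s)>0$ solve
\begin{equation}\label{ode}
r''+r=ar^{1-n},\qquad (r')^2+r^2+\frac{2a}{n-2}r^{2-n}=1 .
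\end{equation}

\begin{lma}\label{model}
The metric $g=ds^2+r^2h$ has $R=n(n-1)$, and $V=r'$ solves \eqref{static}.
\end{lma}

\begin{proof}
By \eqref{ode}, the eigenvalue of $\Ric$ along $\p_s$ is
$$-(n-1)\frac{r''}r=(n-1)(1-ar^{-n}),$$
and the eigenvalue along $\Sph^{n-1}$ is $n-1+ar^{-n}$. The corresponding eigenvalues of $\nabla^2r'$ are
$$r'''=-\big(1+(n-1)ar^{-n}\big)r',\qquad \frac{r'r''}r=(ar^{-n}-1)r' .$$
This gives \eqref{hess}.
\end{proof}

\medskip
{\bf Examples}:
\medskip

{\bf (1)} For $a=0$, the solution $r=\sin s$ on $[0,\pi/2]$ gives the hemisphere.

\medskip
{\bf (2)} For $0<a<a_*=(\frac{n-2}n)^{n/2}$, the function $r$ oscillates between two values $r_-<r_+$. An interval on which it increases from $r_-$ to $r_+$ gives the Schwarzschild--de Sitter triple. Its horizons $\Sigma_\pm$ have surface gravities $\kappa_\pm=|r''|$.

\medskip
{\bf (3)} For $a=a_*$, we have $r^2\equiv\frac{n-2}n$. In place of $r'$, take $V=\sin(\sqrt n\,s)$ on $[0,\pi/\sqrt n]$. This is the Nariai cylinder. Its two horizons have equal area, and both have $\mu=0$.

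\begin{prop}\label{sds}
In Example {\bf (2)}, the following hold:
\begin{enumerate}
\item[(i)] $n\int_MV\,dv=\omega(r_+^n-r_-^n)$ and $\mu(\Sigma_\pm)=\mp(n-1)\kappa_\pm/r_\pm$. In particular, $\Sigma_+$ is cosmological.
\item[(ii)] $|\p M|\to\omega$ as $a\to0$.
\item[(iii)] If $n=3$, $A=|\Sigma_+|$ and $B=|\Sigma_-|$, then $A+\sqrt{AB}+B=4\pi$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $V\,dv=r^{n-1}r'\,ds\,dv_h$, and $-\Ric(\p_s,\p_s)=(n-1)r''/r$ is constant on each horizon. This gives (i). The numbers $r_\pm$ are the positive roots of
$$r^{n-2}(1-r^2)=\frac{2a}{n-2}.$$
They tend to $1$ and $0$ as $a\to0$, which gives (ii). For $n=3$, subtracting the two equations gives $r_+^2+r_+r_-+r_-^2=1$, which is (iii).
\end{proof}

\begin{rmk}
By (ii), the constant $\omega$ in Theorem \ref{main1} cannot be lowered even if $\p M$ is assumed to be disconnected. Examples {\bf (1)} and {\bf (3)} show that neither coefficient in $A+2B\le4\pi$ can be increased.
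\end{rmk}

\section{Static metrics with a cosmological horizon}

Fix a horizon $\Sigma$ of a static triple, with surface gravity $\kappa$, induced metric $h$ and inward unit normal $\nu$. For the moment, $\Sigma$ need not be cosmological. Write
$$\mu=\mu(\Sigma),\qquad A=|\Sigma|,\qquad B=|\p M\setminus\Sigma| .$$
Let $\varphi>0$ be a first eigenfunction of $L=-\Delta_\Sigma-\Ric(\nu,\nu)$.

We use the metric $\bar g=V^{-2}g$ on $M^\circ$, whose geodesics are the paths of light rays. It is complete, because $V$ is bounded by a multiple of the distance to $\p M$.

\begin{lma}\label{fronts}
There are a locally Lipschitz function $t$ on $M^\circ$, a continuous function $c:\Sigma\to(-\infty,\infty]$, and a diffeomorphism $\Phi$ from
$$D=\{(\tau,x)\in\R\times\Sigma\ |\ \tau<c(x)\}$$
onto an open subset of full measure in $M^\circ$, with the following properties:
\begin{enumerate}
\item[(i)] $t\to-\infty$ at $\Sigma$, and $t\to+\infty$ at the other horizons.
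\item[(ii)] $t\circ\Phi=\tau$ and $\Phi^*g=V^2d\tau^2+h_\tau$, where $h_\tau$ is a metric on $\{c>\tau\}\subset\Sigma$.
\item[(iii)] Let $H$ be the mean curvature of the level sets of $\tau$, that is, the divergence of the unit normal $V^{-1}\p_\tau$. Then $h_\tau\to h$ and $H/V\to\mu/\kappa$ uniformly as $\tau\to-\infty$.
\end{enumerate}
\end{lma}

\begin{proof}
By Lemma \ref{defining} in the Appendix, there is a defining function $\rho$ near $\Sigma$ with $V|\nabla\rho|=\kappa\rho$, and with $\p_\nu\rho=1/\varphi$ on $\Sigma$. Put $t=\kappa^{-1}\log\rho$ near $\Sigma$. Then $|dt|_{\bar g}=1$, so the gradient lines of $t$ are unit speed geodesics of $\bar g$.

As curves, these are the gradient lines of $\rho$ for $g$, which extend smoothly to $\Sigma$ and meet it orthogonally. Let $\Phi(\cdot,x)$ be the one that starts at $x\in\Sigma$, parametrized by the value of $t$. We continue it for all later times as a geodesic of $\bar g$.

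Fix $\tau_0$ so negative that $\{t<\tau_0\}$ is a collar of $\Sigma$, bounded by a smooth hypersurface $S_0$. Outside this collar, set
$$t=\tau_0+\operatorname{dist}_{\bar g}(S_0,\cdot).$$
Let $c(x)-\tau_0$ be the distance from $S_0$ to its cut point along $\Phi(\cdot,x)$. For a compact hypersurface in a complete manifold, the cut distance is continuous, and the cut locus is closed and has measure zero. Together with the Gauss lemma, this gives the assertions about $c$ and $\Phi$, and also (ii). Property (i) follows from the completeness of $\bar g$.

For small $\rho=e^{\kappa\tau}$, the level sets form a smooth variation of $\Sigma$ with parameter $\rho$ and initial velocity $\varphi\nu$. In particular, $h_\tau\to h$. As $\Sigma$ is totally geodesic,
$$H=\rho L\varphi+O(\rho^2)=\mu\varphi\rho+O(\rho^2),\qquad V=\kappa\varphi\rho+O(\rho^2).$$
This proves (iii).
\end{proof}

On $D$, write the area form of $h_\tau$ as $j\,dv_h$, so that $dv=Vj\,d\tau\,dv_h$. From now on $\nu$ also denotes $V^{-1}\p_\tau$, and $\II$ is the second fundamental form of the level sets.

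\begin{lma}\label{focus}
On $D$, we have
\begin{equation}\label{ray}
\p_\tau\Big(\frac HV\Big)=-|\II|^2,\qquad
\p_\tau\big(j^{\frac n{n-1}}\big)\le\frac{n\mu}{(n-1)\kappa}\,V^2j .
\end{equation}
\end{lma}

\begin{proof}
The level sets move with normal speed $V$. Hence $\p_\tau j=HVj$ and
\begin{equation}\label{var}
\p_\tau H=-\Delta_{h_\tau}V-\big(\Ric(\nu,\nu)+|\II|^2\big)V .
\end{equation}
By \eqref{static},
$$\Delta_{h_\tau}V=\Delta V-\nabla^2V(\nu,\nu)-H\p_\nu V=-V\Ric(\nu,\nu)-H\p_\nu V .$$
So $\p_\tau H=H\p_\nu V-|\II|^2V$. Since $\p_\tau V=V\p_\nu V$, the first formula follows.

Now put $\Theta=j^{\frac1{n-1}}H/V$. Then
$$\p_\tau\Theta=j^{\frac1{n-1}}\Big(\frac{H^2}{n-1}-|\II|^2\Big)\le0 ,$$
and so $\Theta\le\mu/\kappa$ by Lemma \ref{fronts}(iii). It remains to note that
$$\p_\tau\big(j^{\frac n{n-1}}\big)=\frac n{n-1}\,\Theta V^2j .\qedhere$$
\end{proof}

The next lemma says that the light fronts eventually enclose all the other horizons. Put
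$$\mathcal A(\tau)=\int_{\{c>\tau\}}j(\tau,\cdot)\,dv_h .$$

\begin{lma}\label{enclose}
We have $\limsup_{\tau\to\infty}\mathcal A(\tau)\ge B$.
\end{lma}

\begin{proof}
Choose a smooth vector field $Y$ on $M$ with $|Y|\le1$, equal to the outward unit normal on $\p M\setminus\Sigma$. For $T\in\R$, put
$$\eta=\min\{\max\{t-T,0\},1\}.$$
By Lemma \ref{fronts}(i), $\eta$ vanishes near $\Sigma$ and equals $1$ near the other horizons. In particular, it is Lipschitz on $M$. As $|\nabla t|=1/V$ almost everywhere,
$$
B=\int_M\operatorname{div}(\eta Y)\,dv\le\int_T^{T+1}\mathcal A(\tau)\,d\tau+\int_{\{t>T\}}|\operatorname{div}Y|\,dv .
$$
The last term tends to $0$ as $T\to\infty$.
\end{proof}

\begin{prop}\label{HK}
Every horizon $\Sigma$ of a static triple satisfies
\begin{equation}\label{hk}
A\Big(\frac BA\Big)^{\frac n{n-1}}\le A+\frac{n\mu}{(n-1)\kappa}\int_MV\,dv .
\end{equation}
\end{prop}

\begin{proof}
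Fix $\tau$. For each $x\in\Sigma$, integrate the inequality in \eqref{ray} from $-\infty$ to $\min\{\tau,c(x)\}$. If $c(x)\le\tau$, discard the nonnegative boundary term at $c(x)$. Then integrate over $\Sigma$. Since $V\,dv=V^2j\,d\tau\,dv_h$, we obtain
$$
\int_{\{c>\tau\}}j^{\frac n{n-1}}\,dv_h\le A+\frac{n\mu}{(n-1)\kappa}\int_{\{t<\tau\}}V\,dv .
$$
By H\"older's inequality, the left side is at least $A\,(\mathcal A(\tau)/A)^{\frac n{n-1}}$. Now let $\tau\to\infty$ and use Lemma \ref{enclose}.
\end{proof}

\begin{rmk}
By Proposition \ref{sds}(i), equality holds in \eqref{hk} for both horizons of Example {\bf (2)}. It also holds in Examples {\bf (1)} and {\bf (3)}.
\end{rmk}

To make use of \eqref{hk}, we need a lower bound for $\kappa^{-1}\int_MV\,dv$. By \eqref{flux}, this amounts to showing that the other horizons cannot have small surface gravity. Theorem \ref{bishop} provides exactly this.

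\begin{thm}\label{alldim}
If $\mu\le0$, then $B\le A$, $B<\omega/2$, and \eqref{mu} holds.
\end{thm}

\begin{proof}
The inequality $B\le A$ is immediate from \eqref{hk}. If $B>0$, then $M$ is not the hemisphere, so $2B\le A+B<\omega$ by Theorem \ref{main1}.

Put $W=n\int_MV\,dv$. By Theorem \ref{bishop}, we have $\kappa_i\ge W/\omega$ for every $i$. Using this in \eqref{flux} for the horizons other than $\Sigma$, we get $W\ge\kappa A+WB/\omega$. That is,
$$\frac W\kappa\ge\frac A{1-B/\omega}.$$
Since $\mu\le0$, we may insert this in \eqref{hk}. The result is \eqref{mu}.
\end{proof}

For the rest of this section, $n=3$. Let $K$ be the Gauss curvature of $\Sigma$. The Gauss equation gives $\Ric(\nu,\nu)=3-K$ on $\Sigma$. Testing $L$ with a constant function and using the Gauss--Bonnet theorem, we find
\begin{equation}\label{GB}
\mu A\le2\pi\chi(\Sigma)-3A\le4\pi-3A .
\end{equation}

\begin{lma}\label{nariai}
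If $n=3$ and $A=B=4\pi/3$, then $(M,g)$ is the Nariai cylinder.
\end{lma}

\begin{proof}
We have $\mu\le0$ by \eqref{GB}, and $\mu\ge0$ by \eqref{hk}. So equality holds throughout \eqref{GB}. Hence $\chi(\Sigma)=2$, and the constants are eigenfunctions of $L$ with eigenvalue $0$. Thus $K\equiv3$, and $\Sigma$ is a round sphere.

By \eqref{ray}, $j$ is nonincreasing in $\tau$. So $j\le1$, and $\mathcal A$ is nonincreasing with $\mathcal A\le A$. By Lemma \ref{enclose}, $\mathcal A\equiv A$. Since $c$ and $j$ are continuous, this forces $c\equiv\infty$ and $j\equiv1$. The cut locus is then empty, and $\Phi$ maps $\R\times\Sigma$ onto $M^\circ$.

From $j\equiv1$ we get $H=0$, and then $\II=0$ by \eqref{ray}. Therefore $h_\tau=h$ for all $\tau$, and the Gauss equation gives $\Ric(\nu,\nu)=0$ on every level set. Now \eqref{var} reads $\Delta_hV=0$, so $V$ depends only on $\tau$.

Setting $ds=V\,d\tau$, we have $g=ds^2+h$, and $V''=-3V$ by \eqref{hess}. As $V$ is positive in the interior and vanishes at both ends, the interval has length $\pi/\sqrt3$.
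\end{proof}

\begin{thm}\label{dim3}
If $n=3$ and $\mu\le0$, then $A+2B\le4\pi$. Equality holds only for the hemisphere and the Nariai cylinder.
\end{thm}

\begin{proof}
Put $\alpha=A/4\pi$ and $z=\sqrt{B/A}$. Then $0\le z\le1$ by Theorem \ref{alldim}. Combining \eqref{GB} with \eqref{mu}, we get
\begin{equation}\label{combined}
3\alpha-1\le2\alpha(1-\alpha z^2)(1-z^3).
\end{equation}
Suppose that $A+2B\ge4\pi$, that is,
\begin{equation}\label{suppose}
\alpha(1+2z^2)\ge1 .
\end{equation}
It is enough to show that $(M,g)$ is one of the two models, since both satisfy $A+2B=4\pi$.

If $z=0$, then $A\ge4\pi$, and $M$ is the hemisphere by Theorem \ref{main1}.

If $z=1$, then \eqref{combined} and \eqref{suppose} give $\alpha=1/3$. So $M$ is the cylinder by Lemma \ref{nariai}.

Finally, suppose that $0<z<1$. By \eqref{suppose}, we have $3\alpha-1\ge2\alpha(1-z^2)$. Insert this in \eqref{combined} and divide by $2\alpha(1-z)$ to obtain
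$$1+z\le(1-\alpha z^2)(1+z+z^2).$$
This is equivalent to $\alpha(1+z+z^2)\le1$. Comparing with \eqref{suppose}, we find $z\le z^2$, which is impossible.
\end{proof}

Theorems \ref{alldim} and \ref{dim3}, together with Examples {\bf (1)} and {\bf (3)}, prove Theorem \ref{main2}.

\section*{Appendix}
\setcounter{section}{1}
\setcounter{lma}{0}
\renewcommand{\thesection}{\Alph{section}}

The following is the lemma of Graham and Lee \cite{GL} on special defining functions. We include its proof in the form needed in Section 4.

\begin{lma}\label{defining}
Let $\Sigma$ be a horizon with surface gravity $\kappa$ and inward unit normal $\nu$. Let $\varphi$ be a smooth positive function on $\Sigma$. Then there is a smooth function $\rho\ge0$ on a neighborhood of $\Sigma$ in $M$, vanishing exactly on $\Sigma$, such that $V|\nabla\rho|=\kappa\rho$ and $\p_\nu\rho=1/\varphi$ on $\Sigma$.
\end{lma}

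\begin{proof}
We look for $\rho=Ve^w$. The two conditions become
$$
2\la\nabla V,\nabla w\ra+V|\nabla w|^2=\frac{\kappa^2-|\nabla V|^2}V,\qquad w|_\Sigma=-\log(\kappa\varphi).
$$
The right side of the equation is smooth up to $\Sigma$, because its numerator vanishes on $\Sigma$ and $\nabla V\ne0$ there. Along $\Sigma$, the left side equals $2\kappa\,\p_\nu w$. So this is a noncharacteristic Cauchy problem for an equation of first order. After extending the coefficients smoothly across $\Sigma$, the method of characteristics gives a smooth solution near $\Sigma$.
\end{proof}

\end{document}
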